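\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[margin=3cm]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\CN}{\mathbb{C}^N}
\newcommand{\F}{\mathcal{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\D}{\mathcal{D}}
\DeclareMathOperator{\imag}{Im}
\DeclareMathOperator{\td}{trdeg}
\DeclareMathOperator{\ev}{ev}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{Algebraic dependence and rigidity of CR mappings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a smooth CR manifold of finite type and of CR codimension $d$. We show that, near a generic point, the smallest real-algebraic or real-analytic manifold containing the image of a smooth CR mapping of $M$ has CR codimension at most $d$. Neither algebraicity nor analyticity of $M$ is assumed. For hypersurfaces it follows that any two nonconstant CR mappings into compact real-algebraic sets, of whatever dimensions, are algebraic functions of one another. This gives a rigidity theorem valid in every codimension: if the image of a CR embedding into a sphere lies in no algebraic hypersurface of degree below a bound depending only on the dimensions, then every nonconstant CR mapping into that sphere differs from it by an automorphism. We also obtain the determination of CR mappings, at generic points, by a jet whose order is independent of the source, and we prove that CR mappings defined on a general complex section of a real-analytic CR manifold extend locally to the manifold itself.
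\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

A real hypersurface of $\CN$, $N\geq 2$, has so many local invariants that one expects very few CR mappings from it to a given target. Three classical theorems give a meaning to this expectation. An equivalence of Levi-nondegenerate hypersurfaces is determined by its $2$-jet \cite{CM}. It is algebraic if both hypersurfaces are algebraic \cite{We1}. A CR embedding of complex codimension one into a sphere of large enough dimension is unique up to an automorphism of the sphere \cite{We2}.

The first two theorems have been freed from restrictions on the dimensions. Lamel and Mir \cite{LM} showed that arbitrary pairs of finite mappings can be compared through their jets, and this was carried over to real-analytic sources and algebraic targets of any dimension in \cite{MZ,LMR}; see the survey \cite{LMs}. The algebraicity theorem was extended in \cite{Hu,BER1,CMS,Za}. The third theorem, the only one that compares two mappings without assuming that their jets agree or that the source is algebraic, has remained tied to small codimension. Ebenfelt, Huang and Zaitsev \cite{EHZ1} proved it when the complex codimension is less than half the CR dimension (see also \cite{EHZ2}), and we know of no version for general sources without a restriction of this kind.

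Here we show that two CR mappings with a common source depend on one another in every codimension. The reason is the following dimension inequality. The terminology is explained in \S\ref{s:hulls}.

\begin{thm}\label{t:hull}
Let $M$ be a smooth CR manifold of CR codimension $d$ which is of finite type on a dense subset. Let $h\colon M\to\C^m$ be a smooth CR mapping with values in a real-algebraic $($resp.\ real-analytic$)$ set $E$. Then every point of a dense open subset of $M$ has a neighbourhood $U$ such that
\[
h(U)\subset A\subset E,
\]
where $A$ is a real-algebraic $($resp.\ real-analytic$)$ CR submanifold of finite type and of CR codimension at most $d$.
\end{thm}

In other words, at most $d$ of the relations between $h$ and $\bar h$ really mix the two. All the others come from holomorphic relations among the components of $h$ and from their conjugates. In the algebraic case this reads
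\[
\td_\C \C(h,\bar h)\geq 2\td_\C \C(h)-d,
\]
an inequality of the same nature as the theorem of Ax \cite{Ax} on the exponential function.

When $M$ is itself algebraic (resp.\ analytic) and $h$ is the graph of a mapping, Theorem~\ref{t:hull} is essentially the algebraicity theorem of \cite{CMS,Za} (resp.\ the reflection principle on a dense open set of \cite{Fo,Da}). The proofs of these results rest on the algebraicity (resp.\ analyticity) of the Segre varieties of $M$. Theorem~\ref{t:hull} makes no such assumption. It applies, for instance, to a smooth section of a sphere by a transcendental complex surface, and this is what allows us to compare arbitrary pairs of mappings.

Call a subset of $\C^m$ \emph{curve-free} if it contains no germ of a complex curve. Strictly pseudoconvex hypersurfaces are curve-free, and so are all compact real-analytic sets \cite{DF}.

\begin{thm}\label{t:pairs}
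Let $M\subset\CN$ be a connected smooth minimal hypersurface, let $M_1\subset\C^{m_1}$ and $M_2\subset\C^{m_2}$ be curve-free, and let $h_1\colon M\to M_1$ and $h_2\colon M\to M_2$ be smooth CR mappings, with $h_1$ nonconstant.
\begin{enumerate}
\item[{\rm (i)}] If $M_1$ and $M_2$ are real-analytic sets, then near every point of a dense open subset of $M$ we have $h_2=\Phi\circ h_1$ for some holomorphic map $\Phi$.
\item[{\rm (ii)}] If $M_1$ and $M_2$ are real-algebraic sets, then every component $u$ of $h_2$ satisfies on $M$ an equation $\sum_{i=0}^D P_i(h_1)u^i=0$, where the $P_i$ are holomorphic polynomials of degree at most $D$ and the $P_i(h_1)$ do not all vanish identically. The integer $D$ depends only on $N$, $M_1$ and $M_2$.
\end{enumerate}
\end{thm}

In particular, all nonconstant CR mappings of $M$ into compact real-algebraic sets have the same transcendence degree, which is therefore a CR invariant of $M$. Our main application is to the rigidity problem. We write $S^{2m-1}$ for the unit sphere of $\C^m$.

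\begin{thm}\label{t:rigid}
For all $N,m,m'\geq2$ there is an integer $D$ with the following property. Let $M\subset\CN$ be a connected smooth minimal hypersurface, and let $h_1\colon M\to S^{2m-1}$ be a smooth CR mapping whose image lies in no complex algebraic hypersurface of degree at most $D$. Then every smooth CR mapping $h_2\colon M\to S^{2m'-1}$ is of the form $R\circ h_1$, where $R$ is a rational map sending $S^{2m-1}$ into $S^{2m'-1}$. If $m'=m$ and $h_2$ is nonconstant, then $R$ is an automorphism of the ball.
\end{thm}

The hypothesis on $h_1$ can be checked on a finite jet. It holds for the section of $S^{2m-1}$ by any complex submanifold whose jet of a certain fixed order avoids a proper algebraic set. Thus \emph{a general CR submanifold of a sphere is rigid, whatever its codimension}, even if it is three-dimensional. Some hypothesis is needed, since $(z,w,0)$ and $(z,zw,w^2)$ both send $S^3$ into $S^5$.

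\begin{exa}
Let $\lambda_3,\dots,\lambda_m$ be linearly independent over $\mathbb Q$ and let $\varepsilon>0$ be small. The components of $h=(z,w,\varepsilon e^{\lambda_3z},\dots,\varepsilon e^{\lambda_mz})$ are algebraically independent. The compact hypersurface $M=\{\|h\|=1\}\subset\C^2$ therefore has exactly one nonconstant smooth CR mapping into $S^{2m-1}$ up to automorphisms, and none into a compact real-algebraic subset of $\C^{m-1}$.

Minimality cannot be dropped from Theorem~\ref{t:pairs}: the algebraically independent functions $e^{iw}$ and $e^{i\sqrt2w}$ both send $\{\imag w=0\}$ into the unit circle.
\end{exa}

In \cite{LM} the order of the determining jet depends on the source but not on the target, and for smooth manifolds the conclusion is the equality of Taylor series. The uniformity in Theorem~\ref{t:pairs} gives a counterpart at generic points, in which the order does not depend on the source and the mappings themselves coincide. In contrast with \cite{MZ,LMR} the source need not be analytic, and in contrast with \cite{EL} no nondegeneracy is asked of the mappings.

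\begin{cor}\label{c:jets}
For every curve-free real-algebraic set $M'\subset\C^m$ and every $N\geq2$ there is an integer $k$ with the following property. Every smooth minimal hypersurface $M\subset\CN$ has a dense open subset of points $p$ such that two germs of smooth CR mappings $(M,p)\to M'$ with the same $k$-jet at $p$ are equal.
\end{cor}

\begin{exa}
Exceptional points do occur. Let $\varphi$ be a smooth function near $0\in\C$ which equals $\exp(-(-iw)^{-1/2})$ for $\imag w\geq0$, $w\neq0$. The hypersurface $\imag w=|z|^2+|\varphi(w)|^2$ is smooth and strictly pseudoconvex near $0$. The CR embeddings $(z,\pm\varphi(w),w)$ send it into the Heisenberg hypersurface of $\C^3$ and have the same Taylor series at $0$.
\end{exa}

Rigidity of general submanifolds is not peculiar to spheres or to algebraic manifolds. It is an instance of the following extension theorem. The words ``almost every'' refer to a random perturbation of the Taylor coefficients and are made precise in \S\ref{ss:sections}.

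\begin{thm}\label{t:sections}
Let $M\subset\CN$ be a real-analytic generic submanifold of codimension $d$, and let $M'\subset\C^{N'}$ be any real-analytic set. Almost every complex submanifold $X\subset\CN$ has the following property. Let $\Sigma$ be an open subset of $M\cap X$ which is a generic submanifold of $X$ of codimension $d$ and of finite type. Then every real-analytic CR mapping $\Sigma\to M'$ extends, near each point of a dense open subset of $\Sigma$, to a holomorphic map sending $M$ into $M'$.

If $M$ and $M'$ are real-algebraic, every connected $X$ that lies in no algebraic hypersurface has this property.
\end{thm}

For example, a real-analytic strictly pseudoconvex hypersurface of any dimension has a nonconstant local map into $M'$ as soon as one sufficiently general three-dimensional section has one.

We end with a statement on pairs of proper maps. Apart from the smoothness of its boundary, nothing is assumed about the source domain.

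\begin{cor}\label{c:proper}
Let $\Omega\subset\CN$, $N\geq2$, be a bounded domain with smooth boundary. Let $H_1,H_2$ be proper holomorphic maps from $\Omega$ to unit balls of any dimensions, smooth up to $\partial\Omega$. Then the components of each map are algebraic over the field generated by those of the other. If the balls are the same and the components of $H_1$ are algebraically independent, then $H_2=R\circ H_1$ for an automorphism $R$ of the ball.
\end{cor}

The plan is as follows. In \S\ref{s:hulls} we define the hull of a smooth mapping with respect to a class of holomorphic functions, so that the algebraic and analytic cases can be treated together. In \S\ref{s:statement} we state the dimension inequality in a form that involves no complex conjugation (Theorem~\ref{t:main}), and we prove it in \S\ref{s:proof}. The proof borrows from Ax \cite{Ax} the idea of taking Lie derivatives of abstract differentials. From Baouendi, Ebenfelt and Rothschild it borrows the iteration along Segre sets \cite{BER2}, which also drives \cite{LM}, and the algebraicity of CR orbits \cite{BER1}. The results stated above are deduced in \S\ref{s:end}. The integers $D$ and $k$ come from a compactness argument and are not explicit.

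\section{Classes of functions and hulls}\label{s:hulls}

\subsection{Basic definitions}\label{ss:basic}
Smooth means $\mathcal C^\infty$, and functions and vector fields are complex-valued. A \emph{CR manifold} is a smooth manifold $M$ with a subbundle $T^{0,1}M\subset\C TM$ that meets its conjugate $T^{1,0}M$ only in the zero section. We never use its involutivity. The \emph{CR codimension} is the corank of $T^{1,0}M\oplus T^{0,1}M$. The manifold is of \emph{finite type} at $p$ if the sections of this bundle and their iterated brackets span $\C T_pM$. A mapping $M\to\C^m$ is \emph{CR} if it is annihilated by $T^{0,1}M$.

A real submanifold $A$ of a complex manifold $V$ is \emph{generic} if $TA+iTA=TV$ along $A$. Its CR codimension is then its codimension in $V$. A real-analytic submanifold is \emph{real-algebraic} if it lies locally in a real-algebraic set of the same dimension.

A smooth real hypersurface $M\subset\CN$, $N\geq 2$, is \emph{minimal} if it contains no germ of a complex hypersurface. Its Levi form is then nonzero on a dense open set. By Tr\'epreau's theorem \cite{Tr}, CR functions on $M$ extend holomorphically to one side near every point. Hence, if $M$ is connected, a smooth CR function that vanishes on a nonempty open subset vanishes identically, and the smooth CR functions form an integral domain. We refer to this as \emph{unique continuation}.

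The phrase \emph{after shrinking} means that the open set under consideration is replaced by a suitable nonempty open subset, which need not contain any prescribed point. A local property that can be achieved after shrinking, starting from any open set, holds near every point of a dense open set.

\subsection{Admissible classes}
Classes of the following kind were studied by Wilkie \cite{Wi}.

\begin{defn}
A collection $\F$ of germs of holomorphic functions, at points of the spaces $\C^m$, is an \emph{admissible class} if
\begin{enumerate}
\item[(a)] it contains the germs of all complex polynomials;
\item[(b)] it is closed under composition, partial differentiation, the implicit function theorem, and the conjugation $\phi\mapsto\bar\phi$, where $\bar\phi(x)=\overline{\phi(\bar x)}$;
\item[(c)] every germ in $\F$ has a representative all of whose germs are in $\F$.
\end{enumerate}
\end{defn}

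The class of all holomorphic germs is admissible, and so is the class of algebraic (Nash) germs. A third example will appear in \S\ref{ss:sections}. Until the end of \S\ref{s:proof} we fix an admissible class $\F$.

An \emph{$\F$-manifold} is a locally closed complex submanifold of $\C^m$, of pure dimension, which is locally the graph of a map with components in $\F$ over a coordinate subspace. By (b), the zero set of $\F$-functions with independent differentials is an $\F$-manifold, and so is the local image of an $\F$-manifold under an $\F$-map of constant rank. A \emph{real $\F$-set} is a set defined near each of its points by equations $\rho(x,\bar x)=0$ with $\rho\in\F$.

\subsection{Hulls}
Let $U$ be a nonempty open subset of a smooth manifold and let $u\colon U\to\C^m$ be smooth.

\begin{defn}
An $\F$-manifold $V$ is a \emph{hull} of $u$ if $u(U)\subset V$ and no nonempty open subset of $U$ is sent by $u$ into an $\F$-manifold of smaller dimension.
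\end{defn}

After shrinking, $u$ has a hull: take an $\F$-manifold of least dimension that contains the image of some nonempty open set. A hull remains a hull under further shrinking.

\begin{lem}\label{l:hull}
Let $V$ be a hull of $u$ and let $p\in U$.
\begin{enumerate}
\item[{\rm (i)}] If $\phi\in\F$ is a germ at $u(p)$ and $\phi\circ u=0$ near $p$, then $\phi=0$ on $V$ near $u(p)$. Consequently the germ of $V$ at $u(p)$ is determined by the germ of $u$ at $p$, and a matrix of $\F$-functions on $(V,u(p))$ attains its generic rank at points $u(q)$ with $q$ arbitrarily close to $p$.
\item[{\rm (ii)}] Let $V'$ be a hull of a smooth map $(u,v)$ on $U$. The projection sends the germ of $V'$ at $(u,v)(p)$ into $V$. For $p$ in a dense open set it is a submersion to $V$ at that point.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Use a coordinate projection as a chart of $V$. Let $\psi$ be an $\F$-function on $V$ with $\psi\circ u=0$ near $p$. Then $d\psi$ vanishes at $u(q)$ for all $q$ near $p$, since otherwise a neighbourhood of $q$ would be sent into an $\F$-hypersurface of $V$. By induction all derivatives of $\phi|_V$ vanish at $u(p)$. For the consequences, apply this to the equations of a second hull and to the minors of the matrix.

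(ii) The first assertion follows from (i) applied to $(u,v)$ and the equations of $V$. By (i) there are points $q$ arbitrarily close to $p$ such that the projection has constant rank on $V'$ near $(u,v)(q)$. Its local image is an $\F$-manifold containing the image under $u$ of a neighbourhood of $q$. Hence the rank is $\dim V$.
\end{proof}

\section{Statement of the main result for two systems of vector fields}\label{s:statement}

We shall treat $h$ and $\bar h$ as unrelated mappings. Let $M$ be an open subset of $\mathbb R^s$, and let $\V'$ and $\V''$ be two finite sets of smooth complex vector fields on $M$ such that
\begin{enumerate}
\item[(H1)] $\V'\cup\V''$ spans a subbundle of $\C TM$ of corank $d$;
\item[(H2)] $\V'\cup\V''$ and its iterated brackets span $\C TM$ at every point.
\end{enumerate}
We write $\K'$ (resp.\ $\K''$) for the smooth functions, on any open subset of $M$, that are annihilated by $\V'$ (resp.\ $\V''$). On a CR manifold these will be the CR functions and their conjugates.

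\begin{thm}\label{t:main}
Let $f$ and $g$ be mappings of $M$ with components in $\K'$ and $\K''$ respectively, and let $V$, $W$ and $\A$ be hulls of $f$, $g$ and $(f,g)$. Then
\[
\dim\A\geq\dim V+\dim W-d.
\]
\end{thm}

For the uniform bounds we need the same inequality in abstract differential fields.

\begin{cor}\label{c:field}
Let $F$ be a field of characteristic zero with commuting derivations $\partial_1,\dots,\partial_s$ and field of constants $C$. Let $\V'$ and $\V''$ be finite subsets of the Lie ring $\bigoplus_iF\partial_i$. Assume that they span together a subspace of codimension $d$, and that with their iterated brackets they span the whole space. If $f$ and $g$ are finite tuples in $F$ annihilated by $\V'$ and $\V''$ respectively, then
\[
\td_CC(f,g)\geq\td_CC(f)+\td_CC(g)-d.
\]
\end{cor}

\begin{proof}
Seidenberg's embedding theorem \cite{Se} (see also \cite{PPR}) states that a differential field with $s$ commuting derivations, finitely generated over $\mathbb Q$, embeds in the field of meromorphic functions on a domain of $\C^s$, the derivations becoming the partial derivatives. Apply it to the differential field generated by $f$, $g$ and the coefficients of the vector fields.

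Finitely many elements of a differential field are linearly dependent over the constants if and only if all their generalized Wronskians vanish \cite[Ch.~II, \S1]{Ko}. Hence the dimension over the constants of the span of the monomials of degree at most $e$ in a given tuple is the same before and after the embedding, for every $e$. So the three transcendence degrees are unchanged.

Restrict everything to a small connected piece of a translate of $\mathbb R^s$ on which the data are holomorphic and (H1), (H2) hold. For a real-analytic map of a connected manifold, the dimension of a hull in the Nash class is the transcendence degree of the components. Indeed, a germ of a Nash manifold lies in an algebraic set of the same dimension, and the regular part of an irreducible algebraic set is a Nash manifold. Theorem~\ref{t:main} now gives the inequality.
\end{proof}

The next section is devoted to Theorem~\ref{t:main}. If the inequality fails, there is a nonzero differential which can be written in terms of $\K'$ alone and also in terms of $\K''$ alone, and which vanishes on the tangent vectors of $M$. All its derivatives have the same properties (\S\ref{ss:forms}). An iteration of the kind used for finite jet determination shows that they span a bundle of finite rank (\S\ref{ss:iter}). This bundle prevents a certain larger hull from being of finite type, whereas hulls always are (\S\ref{ss:type}).

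\section{Proof of Theorem \ref{t:main}}\label{s:proof}

\subsection{Differentials and their derivatives}\label{ss:forms}
On an open set $U\subset M$ consider finite formal sums
\[
\omega=\sum_i a_i\,\delta u_i,\qquad a_i,u_i\in\mathcal C^\infty(U).
\]
Near each point $p$ of a dense open set the map $u=(u_i)$ has a hull $V_u$. We call $\omega$ \emph{null} if the covector $\sum a_i(p)\,dx_i$ vanishes on $T_{u(p)}V_u$ for all $p$ in a dense open set. By Lemma~\ref{l:hull}(ii) this condition is unaffected by adding terms with coefficient zero. Hence the null sums form a $\mathcal C^\infty(U)$-submodule. The elements of the quotient will be called \emph{forms}. They can be restricted to open subsets.

By Lemma~\ref{l:hull}(i), if $\phi$ is an $\F$-function with $\phi\circ u=0$, then
\[
\omega_\phi:=\sum_i\phi_{x_i}(u)\,\delta u_i
\]
is null. In particular $u\mapsto\delta u$ is a $\C$-linear derivation. Conversely, near each point of a dense open set, a null sum is a combination of the $\omega_\phi$, with $\phi$ running over local equations of $V_u$.

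If $V_u$ is a hull of $u$ on all of $U$, the forms $\sum a_i\delta u_i$ are just the smooth sections of the vector bundle $u^*T^*V_u$. So, after shrinking, the module generated by finitely many forms is the module of sections of a subbundle. We call it a \emph{finite module} and speak of its rank. After shrinking, any finitely many finite modules can be regarded as subbundles of a single bundle.

Evaluation $\ev\omega=\sum a_i\,du_i$ assigns to a form an ordinary $1$-form on $U$. It is well defined because $u$ takes its values in its hull. We call $\omega$ a \emph{contact form} if $\ev\omega=0$. For a vector field $T$ on $U$ put
\[
\nabla_T\omega=\sum_i\bigl((Ta_i)\,\delta u_i+a_i\,\delta(Tu_i)\bigr).
\]

\begin{lem}\label{l:nabla}
The operator $\nabla_T$ is well defined on forms. The contact forms make up a left module over the ring $\D$ of linear differential operators with smooth coefficients, in which $T$ acts as $\nabla_T$.
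\end{lem}

\begin{proof}
The Leibniz rule $\nabla_T(a\omega)=(Ta)\omega+a\nabla_T\omega$ is clear. For the first assertion it therefore suffices to see that $\nabla_T\omega_\phi$ is null when $\phi\circ u=0$. The function $\psi(x,y)=\sum\phi_{x_i}(x)y_i$ is in $\F$, and $\psi(u,Tu)=T(\phi\circ u)=0$. Direct computation gives $\nabla_T\omega_\phi=\omega_\psi$, which is null.

Since $\delta$ is a derivation, $\nabla_T$ is additive in $T$, and
\[
[\nabla_S,\nabla_T]=\nabla_{[S,T]},\qquad
\nabla_{bT}\,\omega=b\nabla_T\omega+\langle\ev\omega,T\rangle\,\delta b .
\]
Moreover $\ev\nabla_T\omega$ is the Lie derivative of $\ev\omega$ along $T$. So the $\nabla_T$ preserve contact forms and define on them a flat connection. This is the second assertion.
\end{proof}

Let $\Omega'$ (resp.\ $\Omega''$) denote the forms that can be written as $\sum a_i\delta u_i$ with all $u_i$ in $\K'$ (resp.\ $\K''$). The coefficients $a_i$ are arbitrary. A vector field does not in general preserve $\K'$, but we have the following.

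\begin{lem}\label{l:stable}
If $\omega\in\Omega'$ is a contact form, then after shrinking $\nabla_T\omega\in\Omega'$ for every vector field $T$. The same holds for $\Omega''$.
\end{lem}

\begin{proof}
Write $\omega=\sum a_i\delta u_i$ with $u_i\in\K'$. After shrinking and renumbering, $du_1,\dots,du_r$ are pointwise independent and $du_i=\sum_{k\leq r}p_{ik}\,du_k$ for $i>r$. The Lie derivative of this relation along $S\in\V'$ is $0=\sum_k(Sp_{ik})\,du_k$. Hence $p_{ik}\in\K'$.

Since $\ev\omega=0$, we have $\omega=\sum_{i>r}a_i\theta_i$, where $\theta_i=\delta u_i-\sum_kp_{ik}\,\delta u_k$. From $Tu_i=\sum_kp_{ik}Tu_k$ we get
\[
\nabla_T\theta_i=\sum_k\bigl((Tu_k)\,\delta p_{ik}-(Tp_{ik})\,\delta u_k\bigr)\in\Omega'.
\]
The Leibniz rule finishes the proof.
\end{proof}

\subsection{Iteration along Segre chains}\label{ss:iter}
We first prove the form of the finite type criterion of \cite{BER2} that we need.

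\begin{lem}\label{l:rank}
Let $\V$ be a set of formal vector fields at $0\in\C^s$ which, with their iterated brackets, span the tangent space at $0$. For $T_1,\dots,T_k\in\V$ define a formal map $v^k\colon(\C^k,0)\to(\C^s,0)$ by
\[
u\circ v^k=\bigl(e^{t_1T_1}\cdots e^{t_kT_k}u\bigr)(0)
\]
for all formal series $u$. Then $T_1,\dots,T_s$ can be chosen so that $v^s$ has generic rank $s$.
\end{lem}

\begin{proof}
Suppose that $v^k$ has generic rank $k$, where $0\leq k<s$. At $t_{k+1}=0$ the Jacobian matrix of $v^{k+1}$ consists of that of $v^k$ and the column $T_{k+1}\circ v^k$. So we can continue, unless every $T\circ v^k$ with $T\in\V$ is a combination of the $\partial v^k/\partial t_i$ over the fraction field of $\C[[t]]$.

In that case each $T\in\V$ satisfies $(Tu)\circ v^k=\xi_T(u\circ v^k)$ for all $u$, where $\xi_T$ is a combination of the $\partial/\partial t_i$. This property passes to brackets. Applied to $s$ iterated brackets that are independent at $0$, it shows that $v^k$ has generic rank $s$, which is absurd.
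\end{proof}

By a \emph{word} we mean an operator $T_1^{n_1}\cdots T_s^{n_s}$ with $T_i\in\V'\cup\V''$ and $n_i\geq0$. The exponents are arbitrary, but the number of blocks is $s=\dim M$. Let $\D^r$ denote the differential operators of order at most $r$.

\begin{lem}\label{l:words}
Let $r\geq0$. After shrinking, every operator in $\D^r$ is a finite combination of words, with smooth coefficients on the left.
\end{lem}

\begin{proof}
Fix a point $p$ and apply Lemma~\ref{l:rank} to the Taylor series of the vector fields at $p$. If all words annihilate a formal series $u$ at $p$, then $u\circ v^s=0$. Since $v^s$ has full rank, the chain rule gives the same relation for all derivatives of $u$, so $u=0$. The formal series are the full dual of the space of functionals $u\mapsto(Pu)(p)$, $P\in\D$. Hence this space is spanned by the words.

Let $\mathcal W_l$ be the pointwise span of the finitely many words with $n_1+\dots+n_s\leq l$. By Baire's theorem we can choose $p$ so that, for every $l$, both $\mathcal W_l$ and $\mathcal W_l+\D^r$ have constant rank near $p$. For large $l$ they agree at $p$, and therefore near $p$.
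\end{proof}

Call a finite module \emph{mixed} if it consists of contact forms lying in $\Omega'\cap\Omega''$.

\begin{prop}\label{p:finite}
Let $\omega\in\Omega'\cap\Omega''$ be a contact form. After shrinking, $\D\omega$ is a mixed finite module.
\end{prop}

\begin{proof}
We claim that, after shrinking, a mixed finite module $E$ lies in one that is stable under $\nabla_S$ for all $S\in\V'$. Indeed, $E$ lies in the module $G$ generated by finitely many $\delta u_i$ with $u_i\in\K'$, and $G$ is stable because $\nabla_S\delta u_i=0$. Enlarge $E$ to the module generated by $E$ and the $\nabla_SE$, $S\in\V'$. By Lemmas~\ref{l:nabla} and~\ref{l:stable}, after shrinking this is again a mixed finite submodule of $G$. Repeat. The rank is bounded by that of $G$, so the process stops and the claim follows. The same claim holds for $\V''$.

Starting from the module $E_0$ generated by $\omega$ and alternating, we obtain mixed finite modules
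\[
E_0\subset E_1\subset\dots\subset E_{2s},
\]
where $E_{2j-1}$ is stable under $\V'$ and $E_{2j}$ is stable under $\V''$ for $1\leq j\leq s$. Any power of a field in $\V'\cup\V''$ sends $E_{2j-2}$ into $E_{2j}$. Hence every word sends $\omega$ into $E_{2s}$.

Let $r$ be the rank of $E_{2s}$. By Lemma~\ref{l:words}, after shrinking, $\D^{r+1}\omega\subset E_{2s}$. After shrinking once more, $\D^0\omega\subset\dots\subset\D^{r+1}\omega$ are subbundles of $E_{2s}$. Two consecutive ones must coincide, and then they are equal to $\D\omega$.
\end{proof}

\subsection{Hulls are of finite type}\label{ss:type}

\begin{prop}\label{p:type}
Let $f,g,V,W,\A$ be as in Theorem~{\rm\ref{t:main}}. After shrinking $M$, and replacing $\A$ by a neighbourhood of the image, the projections $\pi'\colon\A\to V$ and $\pi''\colon\A\to W$ are submersions, and the holomorphic vector fields tangent to their fibres span $T\A$ together with their iterated brackets.
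\end{prop}

\begin{proof}
The first assertion is Lemma~\ref{l:hull}(ii). Near a point of the image choose a chart of $\A$ of class $\F$ in which $\pi'$ is a coordinate projection, and another such chart for $\pi''$. Let $Y_1,\dots,Y_q$ be the coordinate vector fields along the fibres in these two charts. Their coefficients and their flows belong to $\F$. By Lemma~\ref{l:hull}(i) there is a point $a=(f,g)(p)$ near which the $Y_i$ and their iterated brackets span a subbundle of constant rank $c$. By the Frobenius theorem this subbundle is tangent to the fibres of a holomorphic submersion $I$ defined near $a$. Let $O$ be the fibre of $I$ through $a$.

For $S\in\V'$ the vector $S(f,g)=(0,Sg)$ is tangent to a fibre of $\pi'$. So $S$ annihilates $I\circ(f,g)$. The same holds for $S\in\V''$. By (H2), $I\circ(f,g)$ is constant near $p$. Thus $(f,g)$ sends a neighbourhood of $p$ into $O$.

The map $I$ need not belong to $\F$, but we claim that $O$ is an $\F$-manifold near $a$. Apply Lemma~\ref{l:rank} to the fields $Y_i$ on $O$. It gives a composition $\varphi_t$ of $c$ of their flows, $t\in\C^c$, such that $t\mapsto\varphi_t(a)$ has rank $c$ at points $t^0$ arbitrarily close to $0$. Then $t\mapsto\varphi_{t^0}^{-1}(\varphi_t(a))$ is an $\F$-immersion near $t^0$, and it parametrizes $O$ near $a$. This proves the claim. Since $\A$ is a hull, $c=\dim\A$.
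\end{proof}

\subsection{Completion of the proof of Theorem \ref{t:main}}
Suppose that $e:=\dim V+\dim W-\dim\A$ exceeds $d$. After shrinking, $f^*T^*V$ and $g^*T^*W$ are subbundles of $(f,g)^*T^*\A$, by Lemma~\ref{l:hull}(ii). They span it, so their intersection has rank $e$. The sections of this intersection lie in $\Omega'\cap\Omega''$. Evaluation therefore sends them into the annihilator of $\V'\cup\V''$, which has rank $d$. Hence, after shrinking, the intersection has a nowhere vanishing section $\omega$ which is a contact form.

By Proposition~\ref{p:finite} we may assume that $E=\D\omega$ is a mixed finite module. Its rank $r$ is positive. As $E\subset\Omega'$, we may assume that $E$ lies in a module with a basis $\delta u_1,\dots,\delta u_b$, where $u_i\in\K'$. After shrinking and renumbering, $E$ has a basis
\[
\alpha_i=\delta u_i+\sum_{k>r}c_{ik}\,\delta u_k,\qquad 1\leq i\leq r.
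\]
For $S\in\V'$ the form $\nabla_S\alpha_i=\sum_{k>r}(Sc_{ik})\,\delta u_k$ belongs to $E$, so it is zero. Hence $c_{ik}\in\K'$. In the same way $E$ has a basis
\[
\beta_i=\delta v_i+\sum_{k>r}e_{ik}\,\delta v_k,\qquad 1\leq i\leq r,
\]
with all $v_k$ and $e_{ik}$ in $\K''$.

Put $\tilde f=(u_k,c_{ik})$ and $\tilde g=(v_k,e_{ik})$, and after shrinking let $\mathcal B$ be a hull of $(\tilde f,\tilde g)$. In the formulas for $\alpha_i$ and $\beta_i$, replace $\delta$ by $d$ and each function by the corresponding coordinate. This defines holomorphic $1$-forms $\hat\alpha_i$ and $\hat\beta_i$ on $\mathcal B$. The family $(\hat\alpha_i)$, the family $(\hat\beta_i)$ and their union all have rank $r$ on the image of a dense open set. By Lemma~\ref{l:hull}(i), near a point of the image the two families span one and the same subbundle $\mathcal E\subset T^*\mathcal B$ of rank $r$.

The holomorphic vector fields on $\mathcal B$ that are annihilated by $\mathcal E$ and whose Lie derivative preserves $\mathcal E$ form a Lie algebra. It contains every field that kills the coordinates corresponding to $\tilde f$, because such a field has zero contraction and zero Lie derivative on each $\hat\alpha_i$. Using the $\hat\beta_i$, we see that it also contains every field that kills the coordinates corresponding to $\tilde g$. Proposition~\ref{p:type}, applied to $\tilde f$ and $\tilde g$, now gives $\mathcal E=0$. This contradicts $r>0$. \qed

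\section{Application to CR manifolds and proofs of the results of \S\ref{s:intro}}\label{s:end}

\subsection{Real hulls and factorization}
Let $M$ and $h$ be as in Theorem~\ref{t:hull}, and let $\F$ be any admissible class. After shrinking, a frame $\V'$ of $T^{0,1}M$ and the conjugate frame $\V''$ satisfy (H1) and (H2), and $h$ and $(h,\bar h)$ have hulls $V$ and $\A$. The conjugate $\bar V$ is a hull of $\bar h$. By Lemma~\ref{l:hull}(i), near each point of the image $\A$ is invariant under $(x,\xi)\mapsto(\bar\xi,\bar x)$. Hence $\A$ is there the complexification of the real-analytic submanifold
\[
A=\{x:(x,\bar x)\in\A\}\subset V,
\]
which we call the \emph{real hull} of $h$. It is a real $\F$-set. By Lemma~\ref{l:hull}(i), every real $\F$-set containing the image of a neighbourhood of $p$ contains $A$ near $h(p)$.

After shrinking, $\A\to V$ is a submersion, which means that $A$ is generic in $V$. By Theorem~\ref{t:main},
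\begin{equation}\label{e:codim}
\operatorname{codim}_VA=2\dim V-\dim\A\leq d.
\end{equation}
The tangent spaces to the fibres of the two projections of $\A$ are $T^{0,1}A$ and $T^{1,0}A$ at real points. So after shrinking $A$ is of finite type, by Proposition~\ref{p:type}.

\begin{proof}[Proof of Theorem~{\rm\ref{t:hull}}]
Take for $A$ the real hull of $h$ in the Nash class (resp.\ in the class of all holomorphic germs).
\end{proof}

A mapping for which equality holds in \eqref{e:codim} controls all the others.

\begin{prop}\label{p:factor}
Let $M$ be as in Theorem~{\rm\ref{t:hull}}, and let $h_j\colon M\to\C^{m_j}$, $j=1,2$, be smooth CR mappings. Assume that $h_1$ has a hull $V_1$ and a real hull $A_1$ of codimension exactly $d$ in $V_1$, and that $h_2$ takes its values in a real $\F$-set $M_2$. After shrinking, $(h_1,h_2)$ has a hull $V$, the projection $\pi\colon V\to V_1$ is a submersion, and
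\[
\pi^{-1}(A_1)\subset\C^{m_1}\times M_2.
\]
If $M_2$ is curve-free, then $h_2=\Phi\circ h_1$ for an $\F$-map $\Phi$ sending $A_1$ into $M_2$.
\end{prop}

\begin{proof}
We work near a point of the image at which $\pi$ is a submersion. The real hull $A$ of $(h_1,h_2)$ lies in the real $\F$-set $A_1\times M_2$, and hence in $\pi^{-1}(A_1)$. The latter is a submanifold of $V$ of codimension $d$. By \eqref{e:codim} it coincides with $A$, which gives the inclusion.

The fibres of $\pi$ over $A_1$ are therefore complex submanifolds of $M_2$. If $M_2$ is curve-free they are discrete. Then $V$ is locally the graph of an $\F$-map on $V_1$, which we extend to a neighbourhood by means of a chart.
\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{t:pairs}(i)}]
Let $\F$ be the class of all holomorphic germs. By unique continuation $h_1$ is nonconstant on every open set, so $\dim V_1\geq1$. As $A_1\subset M_1$ and $M_1$ is curve-free, $A_1$ is not open in $V_1$. By \eqref{e:codim} it has codimension one, and Proposition~\ref{p:factor} applies.
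\end{proof}

\begin{rem}
For any $d$, the hypothesis on $A_1$ holds when $h_1$ is a CR-transversal mapping into a generic submanifold $\{\rho=0\}$ of codimension $d$, with $\rho$ in $\F$. Transversality says that $h_1^*\partial\rho$ has rank $d$, so $\{\rho=0\}$ cuts $V_1$ in codimension $d$. Thus the factorization $h_2=\Phi\circ h_1$ holds in every CR codimension for such $h_1$.
\end{rem}

\subsection{General sections}\label{ss:sections}
Let $0<n<N$, let $\psi_0$ be a holomorphic map from the unit polydisc of $\C^n$ to $\C^{N-n}$, and let $\varepsilon_\alpha$, $\alpha\in\mathbb N^n$, be positive numbers with finite sum. We consider the graphs $X=\{w=\psi(z)\}$ of the maps
\[
\psi(z)=\psi_0(z)+\sum_\alpha\varepsilon_\alpha c_\alpha z^\alpha,
\]
where the $c_\alpha$ are independent and uniformly distributed in the unit ball of $\C^{N-n}$. In Theorem~\ref{t:sections}, ``almost every'' means with probability one, for each choice of affine coordinates, of $\psi_0$ and of the $\varepsilon_\alpha$.

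\begin{proof}[Proof of Theorem~{\rm\ref{t:sections}}]
Start with the polynomials over $\mathbb Q$ and countably many complexified local defining functions of $M$ and $M'$, covering both sets. Close this family under composition, differentiation, conjugation and the formation of implicit functions, always on polydiscs with rational centres and radii. The result is a countable family $\F_0$ of holomorphic functions. Let $\F$ consist of the germs of the functions $\phi(\cdot,c)$, where $\phi\in\F_0$ and $c\in\C^l$ is a value given to some of the variables. Then $\F$ is admissible, and $M$ and $M'$ are real $\F$-sets.

We claim that, almost surely, no open piece of $X$ lies in an $\F$-manifold of dimension less than $N$. Such a piece would lie in a smooth hypersurface $\{\phi(z,w,c)=0\}$, and $\phi_w\neq0$ along it because $X$ is a graph. Choose distinct rational points $z^0,\dots,z^l$ under this piece. Then $(\psi(z^0),\dots,\psi(z^l))$ lies in the projection to $\C^{(l+1)(N-n)}$ of
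\[
\{(w^0,\dots,w^l,c):\phi(z^i,w^i,c)=0,\ \phi_w(z^i,w^i,c)\neq0,\ 0\leq i\leq l\}.
\]
This is a manifold of dimension $(l+1)(N-n)-1$, so its projection has measure zero. The law of $(\psi(z^0),\dots,\psi(z^l))$ is absolutely continuous, because polynomials of degree at most $l$ take arbitrary values at $l+1$ points. There are countably many choices of $\phi$ and of the $z^i$, and the claim follows. If $M$ and $M'$ are algebraic we use the Nash class instead. The conclusion of the claim then holds for every connected $X$ lying in no algebraic hypersurface.

Let $X$ satisfy the conclusion of the claim, let $h_1\colon\Sigma\to\CN$ be the inclusion, and let $h_2\colon\Sigma\to M'$ be real-analytic and CR. Since $\Sigma$ is generic in $X$, a complex submanifold containing a piece of $\Sigma$ contains a piece of $X$. So $\CN$ is a hull of $h_1$. The real hull lies in $M$, and by \eqref{e:codim} it is open in $M$. Near the points of a dense open set, Proposition~\ref{p:factor} gives a submersion $\pi\colon V\to\CN$ with $\pi^{-1}(M)\subset\CN\times M'$.

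The mapping $h_2$ extends holomorphically to $X$ near such a point, and the graph of the extension lies in $V$. It is thus a section of $\pi$ over a piece of $X$. Extend it to a local holomorphic section of $\pi$. The second component of this section is the required map.
\end{proof}

\subsection{Uniform bounds}
We use a compactness argument familiar from the study of Ax's theorem (see e.g.\ \cite{Ki}). The following lemma lets us pass between functions and their Taylor series.

\begin{lem}\label{l:generic}
Let $\varphi_1,\dots,\varphi_k$ be smooth functions on a manifold. There is a dense open set of points $p$ such that every linear combination of the $\varphi_i$ whose $k$-jet at $p$ is zero vanishes near $p$.
\end{lem}

\begin{proof}
Let $S_j(p)\subset\C^k$ be the span of the derivatives of order at most $j$ of $(\varphi_1,\dots,\varphi_k)$ at $p$, and put $S_{-1}=0$. On a dense open set $S_0,\dots,S_k$ have locally constant dimension. Near a point of this set $S_{j-1}=S_j$ for some $j\leq k$. This subbundle of the trivial bundle is stable under differentiation, hence constant. A linear form that annihilates it at $p$ therefore annihilates $(\varphi_1,\dots,\varphi_k)$ near $p$.
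\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{t:pairs}(ii)}]
Write $M_1=\{\rho_1(x,\bar x)=0\}$ and $M_2=\{\rho_2(y,\bar y)=0\}$ with real polynomials $\rho_j$. Suppose that for each $\nu\geq1$ the conclusion with $D=\nu$ fails for some $M^\nu$ and $h^\nu=(h_1^\nu,h_2^\nu)$.

By Lemma~\ref{l:generic} and Baire's theorem there is a point $p_\nu\in M^\nu$ with two properties. The Levi form is nonzero at $p_\nu$, and any polynomial in $(h^\nu,\bar h^\nu)$ with zero Taylor series at $p_\nu$ vanishes near $p_\nu$. Take Taylor series in real local coordinates $t_1,\dots,t_{2N-1}$ centred at $p_\nu$.

Let $F$ be the ultrapower of the fraction field of $\C[[t]]$ with respect to a nonprincipal ultrafilter. It carries the derivations $\partial/\partial t_i$ and a conjugation. Its field of constants $C$ is the ultrapower of $\C$, which is algebraically closed. The Taylor series of the $h^\nu$ define a tuple $h=(h_1,h_2)$ in $F$, and $h_1$ is not constant. Those of frames of $T^{0,1}M^\nu$ and their conjugates define vector fields satisfying the hypotheses of Corollary~\ref{c:field} with $d=1$, since first brackets suffice for every $\nu$. Hence
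\begin{equation}\label{e:ultra}
\td_CC(h,\bar h)\geq2\td_CC(h)-1.
\end{equation}

Finitely many polynomials over $C$ are represented by sequences of complex polynomials of bounded degree. Any finitely many identities between them, and any finitely many equations and inequations that they satisfy at $(h,\bar h)$, hold for infinitely many $\nu$. For such $\nu$ the equations hold near $p_\nu$, and the inequations hold simultaneously at points $q$ arbitrarily close to $p_\nu$. We call this \emph{specialization}. We also use the Jacobian criterion: at the generic point of a prime ideal of height $c$ the differentials of its elements have rank $c$, and any $c$ elements with independent differentials generate the ideal in the local ring there.

Put $a=m_1-\td_CC(h_1)$ and $b=m_2-\td_{C(h_1)}C(h)$. Then $a<m_1$. Choose $Q\in C[x]^a$ and $P\in C[x,y]^b$ vanishing at $h$, such that $Q_x(h_1)$ has rank $a$ and $P_y(h)$ has rank $b$.

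Suppose first that the ideal of $(h_1,\bar h_1)$ has height $2a$. Then $\Delta\rho_1\in(Q,\bar Q)$ for a polynomial $\Delta$ with $\Delta(h_1,\bar h_1)\neq0$. After specialization, $\{Q=0\}$ is near $h_1^\nu(q)$ a complex manifold of dimension $m_1-a>0$ contained in $M_1$. This is impossible. So there is a polynomial $r(x,\bar x)$ vanishing at $(h_1,\bar h_1)$ such that $Q,\bar Q,r$ have independent differentials there.

The $2a+2b+1$ polynomials $Q,\bar Q,r,P,\bar P$ then have independent differentials at $(h,\bar h)$. By \eqref{e:ultra} the ideal of $(h,\bar h)$ has height at most $2a+2b+1$. Hence
\begin{equation}\label{e:certificate}
\Delta\rho_2\in(Q,\bar Q,r,P,\bar P)
\end{equation}
for some polynomial $\Delta$ with $\Delta(h,\bar h)\neq0$. After specialization, $\{y:P(h_1^\nu(q),y)=0\}$ is near $h_2^\nu(q)$ a complex manifold of dimension $m_2-b$, and by \eqref{e:certificate} it lies in $M_2$. So $b=m_2$, that is, $h_2$ is algebraic over $C(h_1)$.

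Finally, specialize a nontrivial equation over $C[h_1]$ for each component of $h_2$. For infinitely many $\nu$ we get equations of the required form, of degree independent of $\nu$. They hold near $p_\nu$, and on all of $M^\nu$ by unique continuation. This contradicts the choice of the $h^\nu$.
\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{t:rigid}}]
Suppose that the first assertion with $D=\nu$ fails for $M^\nu$ and $h^\nu$, and repeat the preceding proof with $\rho_1=\|x\|^2-1$ and $\rho_2=\|y\|^2-1$. A polynomial relation for $h_1$ over $C$ would specialize to relations of bounded degree for infinitely many $h_1^\nu$. So $a=0$, and we may take $r=\rho_1$.

Since $b=m'$, after specialization the equations $P=0$ define near $h^\nu(q)$ the graph of a holomorphic map $R$, and $h_2^\nu=R\circ h_1^\nu$ near $q$. By \eqref{e:certificate}, $R$ sends an open piece of $S^{2m-1}$ into $S^{2m'-1}$. By the theorems of Forstneri\v c \cite{Fo} and Cima--Suffridge \cite{CS}, such a map is rational and holomorphic near the closed ball. It therefore sends the whole sphere into $S^{2m'-1}$, and $h_2^\nu=R\circ h_1^\nu$ on $M^\nu$ by unique continuation. This contradiction proves the first assertion. For $m'=m$, a nonconstant $R$ is an automorphism by Alexander's theorem \cite{Al}.
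\end{proof}

\begin{proof}[Proof of Corollary~{\rm\ref{c:jets}}]
The set $M_2=\{(y,y-y'):y,y'\in M'\}$ is real-algebraic and curve-free. Let $D$ be given by Theorem~\ref{t:pairs}(ii) for $M_1=M'$ and this $M_2$, and let $k$ be the number of monomials of degree at most $D$ in $m$ variables.

We must find good points filling an open subset of any given open set $O\subset M$. If all germs of smooth CR mappings into $M'$ at points of $O$ are constant, there is nothing to prove. Otherwise fix a connected open set $U\subset O$ and a nonconstant smooth CR mapping $f\colon U\to M'$. Let $p$ lie in the dense open subset of $U$ given by Lemma~\ref{l:generic} for the monomials of degree at most $D$ in $f$.

Let $g,g'\colon(M,p)\to M'$ have the same $k$-jet, and suppose that a component $u$ of $g-g'$ is not the zero germ. Apply Theorem~\ref{t:pairs}(ii) to $h_1=f$ and $h_2=(g,g-g')$ on a connected neighbourhood of $p$. We get a nontrivial relation $\sum P_i(f)u^i=0$. After cancelling a power of $u$ we may assume that $P_0(f)\not\equiv0$. But $P_0(f)$ is a smooth multiple of $u$, so its $k$-jet at $p$ is zero. By the choice of $p$ and unique continuation it vanishes identically, a contradiction.
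\end{proof}

\begin{proof}[Proof of Corollary~{\rm\ref{c:proper}}]
Near a point farthest from the origin, $\partial\Omega$ is strictly pseudoconvex, hence minimal. Let $M$ be a connected neighbourhood of such a point in $\partial\Omega$. A holomorphic function on $\Omega$ that is continuous up to $M$ and vanishes there is zero. So the $H_j$ are nonconstant on $M$, and they satisfy the same polynomial relations on $M$ as on $\Omega$. It remains to apply Theorems~\ref{t:pairs}(ii) and~\ref{t:rigid} on $M$.
\end{proof}

\end{document}
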